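\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\title{An epiperimetric inequality at every frequency\\ for the lower dimensional obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a logarithmic epiperimetric inequality for the lower dimensional obstacle problem in $\R^3$, at every frequency, for every weight $|x_n|^a$ with $a\in(-1,1)$, and with no closeness assumption. It follows that the blow-up is unique at every free-boundary point. The proof also shows that the admissible frequencies in $\R^3$ form a discrete set. In $\R^n$ the inequality holds with an error that vanishes on functions of three variables, and it gives uniqueness of blow-ups outside a set of Hausdorff dimension at most $n-4$. Homogeneous solutions are not classified: we show instead that a finite dimensional reduction of the energy is definable in an o-minimal structure.
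\end{abstract}

\section*{Introduction}
In the lower dimensional obstacle problem a function is required to stay above an obstacle only along a hyperplane. Let $n\ge3$, $a\in(-1,1)$, $s:=\frac{1-a}2$, $d\mu_a:=|x_n|^a\,dx$ and $B_1':=B_1\cap\{x_n=0\}$. All functions are even in $x_n$. A \emph{solution} is a function $u\not\equiv0$ that minimizes $\int_{B_1}|\nabla v|^2\,d\mu_a$ in the class $\mathfrak A_u$, where
\[
\mathfrak A_g:=\{v\in g+H^1_0(B_1,\mu_a)\,:\,v\ge0\text{ on }B_1'\}.
\]
For $s=1/2$ this is the Signorini problem. In general it is the local form of the obstacle problem for $(-\Delta)^s$, with zero obstacle \cite{CS,CSS}. The free-boundary $\Gamma(u)$ is the boundary in $B_1'$ of $\{u=0\}\cap B_1'$.

For $x_0\in\Gamma(u)$ Almgren's frequency function
\[
N^{x_0}(r):=\frac{r\int_{B_r(x_0)}|\nabla u|^2\,d\mu_a}{H^{x_0}(r)},\qquad
H^{x_0}(r):=\int_{\partial B_r(x_0)}u^2|x_n|^a\,d\HH^{n-1},
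\]
is nondecreasing, and $N^{x_0}(0^+)\ge1+s$ \cite{ACS,CS,CSS}. We write $\Gamma_\la(u)$ for the set of free-boundary points with $N^{x_0}(0^+)=\la$. At such a point the normalized rescalings of $u$ converge along subsequences to $\la$-homogeneous solutions, the \emph{blow-ups}. Following Weiss \cite{Weiss}, their uniqueness can be deduced from an \emph{epiperimetric inequality} for the energy
\[
W_\la(v):=\int_{B_1}|\nabla v|^2\,d\mu_a-\la\int_{\partial B_1}v^2|x_n|^a\,d\HH^{n-1}.
\]

At the lowest frequency $\la=1+s$, Geraci \cite{Ger} proved that $\inf_{\mathfrak A_c}W_\la\le(1-\kappa)W_\la(c)$ for every admissible $\la$-homogeneous $c$. This extended results of Focardi and Spadaro \cite{FS16} and of Garofalo, Petrosyan, Pop and Smit Vega Garcia \cite{GPS,GPPS}. Explicit constants were found by Colombo, Spolaor and Velichkov \cite{CSV} for $s=1/2$ and by Carducci \cite{Car} for all $s$.

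At the frequencies $2m$ blow-ups are unique \cite{GP,GR} and a logarithmic epiperimetric inequality holds \cite{CSV,Car}. At the frequencies $2m+2s$ uniqueness, rates of convergence and epiperimetric inequalities near a blow-up are given in \cite{FRS,SYi,CV,CC}. For $n=3$, $s=1/2$ and $\la=7/2$, Savin and Yu \cite{SY} proved uniqueness at the points where some blow-up is a half-space solution. All these results start from an explicit family of blow-ups. However, Franceschini and Savin \cite{FSa} showed that already in $\R^3$ there are infinitely many further frequencies, and no classification is known.

For the free-boundary as a whole, rectifiability \cite{FS18} leads to uniqueness $\HH^{n-2}$-almost everywhere \cite{CSVae}. The best result we know is due to Franceschini and Serra \cite{FSe}: for $s=1/2$, blow-ups are unique outside a set of dimension at most $n-3$.

The goal of this paper is an inequality that holds at all frequencies. We denote by $\nabla_L$ the component of the gradient along a subspace $L$.

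\begin{teo}[Epiperimetric inequality]\label{t:epi}
Let $n\ge3$, $s\in(0,1)$ and $\la\ge1+s$. There exist $\gamma=\gamma(s,\la)\in(0,1)$ and $\kappa,C>0$, depending on $n,s,\la$, with the following property. Let $c\in H^1(B_1,\mu_a)$ be $\la$-homogeneous, with $c\ge0$ on $B_1'$ and $\int_{\partial B_1}c^2|x_n|^a\,d\HH^{n-1}\le1$. Then for every $(n-3)$-dimensional subspace $L\subset\{x_n=0\}$
\begin{equation}\label{e:epi}
\inf_{v\in\mathfrak A_c}W_\la(v)\le W_\la(c)-\kappa\,\Phi\big(W_\la(c)\big)+C\int_{B_1}|\nabla_Lc|^2\,d\mu_a,
\qquad \Phi(t):=\min\{t_+,t_+^{1+\gamma}\}.
\end{equation}
In particular, if $n=3$ and $0\le W_\la(c)\le1$, then
\[
\inf_{v\in\mathfrak A_c}W_\la(v)\le\big(1-\kappa W_\la(c)^\gamma\big)W_\la(c).
\]
\end{teo}

One cannot take $\gamma=0$ in general (Remark~\ref{r:sharp}). To state the consequences we set $u_{x_0,r}:=r^{-\la}u(x_0+r\,\cdot)$ for $x_0\in\Gamma_\la(u)$, and $\alpha:=\frac{1-\gamma}{2\gamma}$. We denote by $\mathcal A$ the set of $\la\ge1+s$ for which there is a $\la$-homogeneous solution in $\R^3$.

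\begin{teo}\label{t:3d}
Let $n=3$ and $s\in(0,1)$.
\begin{itemize}
\item[(i)] Every bounded subset of $\mathcal A$ is finite.
\item[(ii)] For every solution $u$, every $\la$ and every $x_0\in\Gamma_\la(u)$ there is a nonzero $\la$-homogeneous solution $u_{x_0}$ such that, as $r\downarrow0$,
\begin{equation}\label{e:rate}
\|u_{x_0,r}-u_{x_0}\|_{L^2(\partial B_1,|x_n|^a)}=O\big(|\log r|^{-\alpha}\big).
\end{equation}
\item[(iii)] Each set $\Gamma_\la(u)$ is locally contained in a single $C^1$ curve.
\end{itemize}
\end{teo}

\begin{teo}\label{t:nd}
Let $n\ge4$, $s\in(0,1)$, and let $u$ be a solution. There is a set $\Sigma$ of Hausdorff dimension at most $n-4$ such that every $x_0\in\Gamma(u)\setminus\Sigma$ has a frequency $\la\in\mathcal A$, and \eqref{e:rate} holds with a nonzero $\la$-homogeneous solution $u_{x_0}$.
\end{teo}

We do not know whether the last term of \eqref{e:epi} can be dropped for $n\ge4$, nor whether $\Sigma$ can be taken empty. Our constants are not effective, so at the special frequencies listed above the earlier estimates remain more precise.

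The proof goes through a \L ojasiewicz inequality, in the spirit of Simon \cite{Sim83}. The passage from such an inequality to an epiperimetric one appears in \cite{CSVp} for obstacle problems, and in \cite{CV26} for one-phase cones with an isolated singularity. Here the energy on the sphere reduces to a function $f$ of finitely many variables, but $f$ need not be analytic, because components of the contact set can appear, vanish or merge.

For $n=3$ we show that the contact set has a bounded number of arcs, and we compute how the energy depends on their endpoints, through all possible collisions. It follows that $f$ is definable in the o-minimal structure $\R_{\rm an,exp}$. Definability gives a gradient inequality with an unspecified modulus, as in Kurdyka \cite{Kur}. For $s=1/2$ it does not by itself give a power, since collisions produce logarithms. We prove that the sign conditions of the obstacle problem make the energy monotone in each of these logarithms, and this yields the power.

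The step from $\R^3$ to $\R^n$ uses several known ideas: the \L ojasiewicz inequality of a cross-section \cite{Sim95}, the comparison of frequencies at nearby points \cite{FS18}, the counting of good scales \cite{FSe}, and the covering argument of Cheeger and Naber \cite{CN}.

The paper is organized as follows. Sections~\ref{s:prel} and~\ref{s:freq} collect known facts. Section~\ref{s:red} introduces $f$ and bounds the number of arcs. Section~\ref{s:slit} studies the linear problem on a slit sphere. Section~\ref{s:epi} proves the epiperimetric inequality, the discreteness of $\mathcal A$ and the uniqueness of blow-ups. Section~\ref{s:reg} deals with the regularity of $\Gamma_\la(u)$. The Appendix contains a computation by separation of variables.

\section{Preliminary results}\label{s:prel}
We fix $\la\ge1+s$ and set
\[
\Lambda:=\la(\la+n-2+a),\qquad\beta:=2\la+n-2+a.
\]
On $\Sp^{n-1}$ we use the measure $d\omega:=|x_n|^a\,d\HH^{n-1}$, and $\|\cdot\|$ is the norm of $L^2(\omega)$. Let $H^1$ be the space of even functions in $H^1(\Sp^{n-1},\omega)$, and let $\KK$ be the cone of those whose trace on $\{x_n=0\}$ is nonnegative. We define
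\[
F(c,\zeta):=\int_{\Sp^{n-1}}(\nabla c\cdot\nabla\zeta-\Lambda c\zeta)\,d\omega,\qquad F(c):=F(c,c),
\]
and we write $F_n$ when the dimension matters. An integration by parts in $r$ gives
\begin{align}
W_\la\big(r^\la\phi_r(\theta)\big)&=\int_0^1r^{\beta-1}\big(F(\phi_r)+r^2\|\partial_r\phi_r\|^2\big)\,dr,\label{e:slice}\\
\int_{\R^n}\nabla(r^\la c)\cdot\nabla\psi\,d\mu_a&=\int_0^\infty r^{\la+n-3+a}F\big(c,\psi(r\,\cdot)\big)\,dr\label{e:slice2}
\end{align}
for compactly supported $\psi$. We identify $c\in H^1$ with its $\la$-homogeneous extension, so that $W_\la(c)=F(c)/\beta$. By \eqref{e:slice2}, a nonzero $c\in\KK$ extends to a solution if and only if $F(c,w-c)\ge0$ for all $w\in\KK$. The same equivalence holds locally on the sphere.

\begin{teo}[\cite{CSS}, {\cite[Theorem 2.1]{FS18}}]\label{t:regularity}
If $u$ is a solution in $B_1$, then $u$ and $x_n^a\partial_nu$ are H\"older continuous in $\overline{B_{1/2}}\cap\{x_n\ge0\}$, with norms bounded by $C\|u\|_{L^2(B_1,\mu_a)}$.
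\end{teo}

A set or a function is \emph{definable} if it is described by a first-order formula over $\R$ involving polynomials, the exponential, and real analytic functions restricted to compact boxes.

\begin{teo}[\cite{DM,DMM94}]\label{t:omin}
The definable sets form an o-minimal structure. Consequently \cite{vdD}, a definable function on $(0,1)$ is $C^1$ and monotone near $0$, and every definable family of nonempty sets has a definable selection.
\end{teo}

We also use the formal expansion of definable functions of one variable $\eps\downarrow0$.

\begin{teo}[\cite{DMM97,DMM01}]\label{t:trans}
The ordered field of germs at $0^+$ of definable functions embeds over $\R$ in the field of logarithmic-exponential series. The embedding commutes with $\exp$, $\log$ and restricted analytic functions.
\end{teo}

We need only the following properties of these series. They are formal sums $\sum x_\nn\nn$ with real coefficients and reverse well-ordered support, in an ordered group of \emph{monomials} $\nn$. This group is closed under real powers and contains $\eps$ and $\log(1/\eps)$. The logarithm of a monomial is a series supported on monomials $>1$. Analytic functions act on bounded elements through their Taylor series.

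\section{Frequency formula}\label{s:freq}
Let $u$ be a solution and $x_0\in\Gamma(u)$. We omit $x_0$ from the notation and set $D(r):=\int_{B_r(x_0)}|\nabla u|^2\,d\mu_a$. For a.e.\ $r$ one has (see \cite{CSS} or \cite[Section 2]{Ger})
\begin{equation}\label{e:HD}
\frac{rH'}{H}=n-1+a+2N,\qquad D=\int_{\partial B_r(x_0)}u\,\partial_\nu u\,|x_n|^a,\qquad
D'=\frac{n-2+a}rD+2\int_{\partial B_r(x_0)}(\partial_\nu u)^2|x_n|^a.
\end{equation}

\begin{lem}\label{l:freq}
Let $\tilde u:=u(x_0+r\,\cdot)/\|u(x_0+r\,\cdot)\|$, and let $c$ be the $\la$-homogeneous extension of its trace. Set $e:=N(r)-\la$ and $X:=\|\partial_\nu\tilde u-\la\tilde u\|^2$. For a.e.\ $r$,
\[
rN'=2\|\partial_\nu\tilde u-N\tilde u\|^2,\qquad X=\tfrac12rN'+e^2,\qquad
\inf_{\mathfrak A_c}W_\la=W_\la(\tilde u)=e,\qquad W_\la(c)=e+X/\beta.
\]
\end{lem}
\begin{proof}
By \eqref{e:HD}, $\int\tilde u\,\partial_\nu\tilde u\,d\omega=N$ and $rN'=2\|\partial_\nu\tilde u\|^2-2N^2$. This gives the first two identities. The third is the minimality of $\tilde u$. Finally, the formula for $D'$ gives $F(c)=(n-2+a)N+\|\partial_\nu\tilde u\|^2-\Lambda=\beta e+X$.
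\end{proof}

\section{Reduction to finitely many variables}\label{s:red}
In this section and in the next one $n=3$. We denote by $E$ the equator $\Sp^2\cap\{x_3=0\}$.

Let $V\subset H^1$ be the span of the eigenfunctions of the weighted spherical Laplacian with eigenvalue at most $\Lambda+2$. Let $\Pi$ be the $L^2(\omega)$-orthogonal projection on $V$, and let $|\cdot|$ be the $L^2(\omega)$ norm on $V$. Then $F(w)+(\Lambda+2)|\Pi w|^2\ge2\|w\|^2$. For $\tau>0$ we set
\[
\BB:=\Sp^2\cap\{|x_3|<\tau\},\qquad Tw:=\sqrt{\Lambda+2}\;\Pi\big(w\,\mathbf 1_{\Sp^2\setminus\BB}\big),\qquad Q(w):=F(w)+|Tw|^2.
\]
Since $\Pi$ has finite rank, $T\to\sqrt{\Lambda+2}\,\Pi$ in operator norm as $\tau\to0$. We fix $\tau$ so small that $Q(w)\ge\|w\|^2$. Then $Q$ is coercive on $H^1$. In particular \emph{$F$ is coercive on the functions that vanish outside the band $\BB$}.

For $p\in V$ we define
\[
\GG_p(w):=F(w)+|Tw-p|^2=Q(w)-2p\cdot Tw+|p|^2,\qquad f(p):=\min_{\KK}\GG_p.
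\]
The minimizer $c_p$ is unique, and it is characterized in $\KK$ by
\begin{equation}\label{e:VI}
Q(c_p,w-c_p)\ge p\cdot T(w-c_p)\qquad\text{for all }w\in\KK.
\end{equation}

\begin{lem}\label{l:f}
\begin{itemize}
\item[(i)] The map $p\mapsto c_p\in H^1$ is Lipschitz. The function $f$ is $C^1$ and positively $2$-homogeneous, and $\nabla f(p)=2(p-Tc_p)$.
\item[(ii)] Let $c\in\KK$, $p:=Tc$ and $d:=F(c)-f(p)$. Then for $\eta\in[0,1]$
\[
\|c_p-c\|^2\le d,\qquad|\nabla f(p)|^2\le Cd,\qquad F\big(c+\eta(c_p-c)\big)\le F(c)-\eta d.
\]
\item[(iii)] The function $c_p$ is continuous in $\BB$, and $Q(c_p,\zeta)-p\cdot T\zeta=\int_E\sigma_p\zeta$ for all $\zeta\in H^1$. Here $\sigma_p\ge0$ is continuous, and on $E$ we have $\sigma_pc_p=0$ and $\sigma_p+c_p\le C|p|$.
\end{itemize}
\end{lem}
\begin{proof}
(i) By \eqref{e:VI}, $Q(c_p-c_{p'})\le(p-p')\cdot T(c_p-c_{p'})$, which gives the Lipschitz bound. For the gradient, use $f(p')\le\GG_{p'}(c_p)=f(p)+2(p-Tc_p)\cdot(p'-p)+|p'-p|^2$ and exchange $p$ and $p'$. Homogeneity holds because $\KK$ is a cone.

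(ii) We have $\GG_p(c)=F(c)$, so \eqref{e:VI} gives $d\ge Q(c-c_p)$. Moreover $\nabla f(p)=2T(c-c_p)$. The last inequality holds because $F\le\GG_p$ and $\GG_p$ is convex.

(iii) We have $T\zeta=0$ if $\zeta$ is supported in $\BB$. Hence $r^\la c_p$ solves the obstacle problem in the cone over $\BB$, and Theorem~\ref{t:regularity} applies.
\end{proof}

A \emph{slit of order $P\ge2$} consists of distinct \emph{marked points} $\xi_1,\dots,\xi_P\in E$ and a union $Z$, possibly empty, of some of the $P$ closed arcs into which they cut $E$. Its \emph{type} is the set of indices $i$ for which the arc starting counterclockwise at $\xi_i$ belongs to $Z$. Let $H^1_Z$ be the space of functions in $H^1$ with zero trace on $Z$, and let $c_{p,Z}$ minimize $\GG_p$ on $H^1_Z$. Then
\begin{equation}\label{e:lin}
Q(c_{p,Z},\zeta)=p\cdot T\zeta\quad\text{for all }\zeta\in H^1_Z,\qquad f_Z(p):=\GG_p(c_{p,Z})=|p|^2-p\cdot Tc_{p,Z}.
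\end{equation}

\begin{prop}[Number of arcs]\label{p:arcs}
There is $P$ such that for every $p\in V$ we have $c_p=c_{p,Z}$ for some slit $Z$ of order $P$.
\end{prop}
\begin{proof}
It suffices to bound the number of components of $\{c_p>0\}\cap E$. Indeed, we can then take for $Z$ the union of the nondegenerate arcs of $\{c_p=0\}\cap E$. The function $\sigma_p$ vanishes outside $Z$ by continuity, so $c_p$ satisfies \eqref{e:lin}.

Let $\BB':=\{|x_3|<\tau/2\}$ and $\mathcal C:=\{x_3=\tau/2\}$, as subsets of $\Sp^2$. For $w=c_p-c_{p'}$, testing \eqref{e:VI} with $c_p-\zeta$ and with $c_{p'}+\zeta$ gives
\begin{equation}\label{e:sub}
F(w,\zeta)\le0\qquad\text{if $\zeta=\eta w\in H^1$ vanishes outside $\BB$ and }0\le\eta\le1.
\end{equation}

\textbf{Step 1: From arcs to zeros on $\mathcal C$.}
Suppose that $\{c_p>0\}\cap E$ has $k\ge2$ distinct components $(\alpha_i,\beta_i)$, written in terms of the longitude. Our construction is invariant under rotations about the $x_3$-axis, so $c_p(\cdot+h)=c_{p'}$ for some $p'$. For small $h>0$ the function $w:=c_p-c_{p'}$ is negative at each $\alpha_i$ and positive at each $\beta_i-h$. It therefore takes alternating signs at $2k$ points of $E$.

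Consider the components of $\{w\ne0\}$ in the annulus $\{0\le x_3\le\tau/2\}$. Each of them meets $\mathcal C$. Otherwise we could take for $\eta$ in \eqref{e:sub} the indicator function of that component and of its reflection, and we would get $F(\zeta)\le0$ with $\zeta\neq0$.

Our $2k$ points lie in different components. Indeed, a path joining two of them inside $\{w\neq0\}$ would separate a point of the opposite sign from $\mathcal C$. Hence $w$ has at least $2k$ zeros on $\mathcal C$.

\textbf{Step 2: The number of zeros is bounded.}
Let $\hat c_p$ be the unconstrained minimizer of $\GG_p$, which is linear in $p$. Let $V_0:=\{p:\hat c_p=0\text{ in }\BB\}$. For $p_0\in V_0$, \eqref{e:VI} gives $c_{p+p_0}=c_p+\hat c_{p_0}$. So in Step~1 we may assume $p-p'\perp V_0$, without changing $w$ in $\BB$.

Suppose that $k$ is unbounded. By Lemma~\ref{l:f}(i) we find a sequence along which $w_j:=(c_{p_j}-c_{p_j'})/|p_j-p_j'|$ converges weakly in $H^1$ to some $w$, and $(p_j-p_j')/|p_j-p_j'|$ converges to a unit vector $p\perp V_0$. Then
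\begin{equation}\label{e:limit}
Q(w,\zeta)=p\cdot T\zeta\qquad\text{for all $\zeta$ vanishing on }E.
\end{equation}
In $\{0<x_3<\tau\}$ the $w_j$ solve a linear elliptic equation with analytic coefficients. So they converge there locally in $C^\infty$, and $w$ is analytic there. The number of zeros of $w_j$ on $\mathcal C$ tends to infinity. By Rolle's theorem $w|_{\mathcal C}$ has a zero of infinite order, and thus $w=0$ on $\mathcal C$.

Letting $\eta\uparrow\mathbf 1_{\BB'}$ in \eqref{e:sub}, we obtain
\[
\int_{\BB'}\big(|\nabla w_j|^2-\Lambda w_j^2\big)\,d\omega\le\int_{\partial\BB'}w_j\,\partial_\nu w_j\,|x_3|^a\longrightarrow0.
\]
Hence $F(w\mathbf 1_{\BB'})\le0$. So $w=0$ in $\BB'$, and by analyticity in $\BB$. The identity \eqref{e:limit} now holds also for $\zeta$ supported in $\BB$, and therefore for every $\zeta$. This means that $w=\hat c_p$ and $p\in V_0$, a contradiction.
\end{proof}

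\section{The linear problem on a slit sphere}\label{s:slit}
We study how $c_{p,Z}$ depends on the marked points. For $\xi\in E$ let $z_\xi=x+iy=re^{i\theta}$ be the stereographic coordinate that vanishes at $\xi$ and equals $\tan(\varphi/2)$ at the point of $E$ with longitude $\varphi$ from $\xi$. Then
\begin{equation}\label{e:stereo}
F(w)=\int\Big(|\nabla w|^2-\frac{4\Lambda w^2}{(1+r^2)^2}\Big)\Big(\frac{2|y|}{1+r^2}\Big)^a dx\,dy,
\qquad z_\xi=\frac{z_{\xi'}+t}{1-tz_{\xi'}}\quad\text{if }t=z_\xi(\xi').
\end{equation}
The equation associated with $F$ separates in the variables $(r,\theta)$. The angular eigenfunctions $Y_k$, the radial solutions $R_k^\pm$ and the constant $B$ are described in Lemma~\ref{l:ode}.

\subsection{Charts near collisions}
We describe collisions by trees, as in the Fulton--MacPherson compactification \cite{FM}. A \emph{pattern} consists of the following data:
\begin{itemize}
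\item a rooted tree with root $o$ and leaves $1,\dots,P$; the other vertices are called \emph{inner};
\item distinct points $\xi_J^*\in E$ for the children $J$ of $o$, for which we set $t_J^*:=0$;
\item for each inner vertex, distinct numbers $t_J^*\in[-\frac12,\frac12]$ for its children $J$.
\end{itemize}
Given a pattern we fix a small $\rho>0$. We require that the discs $\{|z-t_J^*|\le8\rho\}$ of the children of each inner vertex be disjoint and contained in $\{|z|<1\}$. We also require that the caps $\{|z_{\xi_J^*}|\le8\rho\}$ be disjoint and contained in $\BB$, and that $B\rho$ be smaller than a suitable absolute constant.

From now on $I$ denotes the parent of $J$. The \emph{chart} of size $\epsilon$ has parameters $t_J\in(t_J^*-\epsilon,t_J^*+\epsilon)$ for $J\neq o$, and $q_J\in(0,\epsilon)$ for $J$ inner. They define scales $\delta_J$ and centers $\xi_J\in E$ by
\[
\delta_o:=1,\qquad\delta_J:=\rho\,q_J\delta_I,\qquad z_{\xi_J^*}(\xi_J)=t_J\ \text{ if }I=o,\qquad z_{\xi_I}(\xi_J)=\delta_It_J\ \text{ if }I\ne o.
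\]
The marked points are the centers of the leaves. They depend semialgebraically on $(t,q)$, and for small $\epsilon$ they are distinct.

\begin{lem}\label{l:cover}
Assign an arbitrary size $\epsilon>0$ to each pattern. Then finitely many of the resulting charts cover all $P$-tuples of distinct points of $E$.
\end{lem}
\begin{proof}
For $I\subset\{1,\dots,P\}$ nonempty set $\xi_I:=\xi_{\min I}$ and $\delta_I:=\operatorname{diam}\{\xi_i\}_{i\in I}$. Let $\iota(\xi)$ be the list of the points $\xi_i$ and of all the vectors $(\xi_i-\xi_I)/\delta_I$ with $i\in I$ and $\#I\ge2$. The range of $\iota$ has compact closure.

A point $\iota^*$ of this closure determines a pattern. The children of the root are the classes of indices on which the limit of $\xi_i$ is constant. The children of a class $I$ with $\#I\ge2$ are the subclasses on which the limit of $(\xi_i-\xi_I)/\delta_I$ is constant. There are at least two of them, so the construction ends.

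As $\iota(\xi)\to\iota^*$, the centers of the children of the root converge to distinct points, and $\delta_J/\delta_I\to0$ for every inner $J$. Since $|z_\xi(\xi')|=|\xi'-\xi|/|\xi'+\xi|$, the numbers $z_{\xi_I}(\xi_J)/\delta_I$ converge to limits in $[-\frac12,\frac12]$, which are distinct for distinct children of $I$. Thus all $\xi$ with $\iota(\xi)$ near $\iota^*$ lie in the chart of this pattern. We conclude by compactness.
\end{proof}

\subsection{Dependence on the marked points}
For $a=0$ we introduce one more variable $\ell_J$ for each inner vertex. Its \emph{true value} is $\ell_J=\log(1/q_J)$. We set
\begin{equation}\label{e:pi}
\pi:=\big(t,\,(q_J^s,q_J^{1-s},q_J^{|a|})_J\big)\quad\text{if }a\ne0,\qquad
\pi:=\big(t,\,(q_J^{1/2},1/\ell_J,q_J\ell_J)_J\big)\quad\text{if }a=0.
\end{equation}
At true values, $\pi$ is a definable function of $(t,q)$, and it is close to $\pi^*:=(t^*,0)$ when $\epsilon$ is small.

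\begin{prop}\label{p:mero}
Fix a pattern and a type. There are a function $\Delta(\pi)$ and linear maps $\mathcal M(\pi):V\to V\times\R^P$, real analytic near $\pi^*$, with the following property. In a sufficiently small chart, at true values, $\Delta(\pi)\neq0$ and
\[
\mathcal M(\pi)p/\Delta(\pi)=(Tc_{p,Z},m_1,\dots,m_P),
\]
where $m_i$ is a positive multiple of $c_{p,Z}(\xi_i)$ whenever $\xi_i\notin Z$.
\end{prop}
\begin{proof}
We use an overlapping decomposition of the sphere, as in Schwarz's alternating method. For $J$ inner we define the \emph{neck}
\[
A_J:=\{r_J^-<|z_{\xi_J}|<r_J^+\},\qquad r_J^-:=2\delta_J,\quad r_J^+:=2\rho\delta_I,\quad\text{so that }r_J^-/r_J^+=q_J.
\]
For $I$ inner or $I=o$ we define the \emph{piece} $\Omega_I$. It is obtained from $\{|z_{\xi_I}|<2r_I^-\}$, or from $\Sp^2$ if $I=o$, by removing the caps $\{|z_{\xi_J}|\le r_J^+/2\}$ of the inner children $J$ of $I$.

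The pieces are pairwise disjoint, and so are the necks. The neck $A_J$ meets $\Omega_J$ in $\{r_J^-<r<2r_J^-\}$ and $\Omega_I$ in $\{r_J^+/2<r<r_J^+\}$. All these sets, except $\Omega_o$, lie in $\BB$.

A neck contains no marked point. So each of the two segments of $E\cap A_J$ is either contained in $Z$ or disjoint from it, in a way that is constant in the chart. Let $j\in\{0,1,2\}$ be the number of those contained in $Z$. On the circles of $A_J$ we identify functions with their coefficients in the corresponding basis $(Y_k)$.

\textbf{Step 1: The necks.}
We drop the index $J$. By Lemma~\ref{l:ode}, the $k$-th coefficient of a solution in the neck is a combination of $R_k^+$ and $R_k^-$. Let $\mathcal N_k$ be the $2\times2$ matrix that maps its values at $r^+,r^-$ to its values at $r^+/2,2r^-$. In the values of $R_k^-$ at $r^-$ and $2r^-$ we write $-\ell$ in place of $\log(r^-/r^+)$. We claim that the $\mathcal N_k$ are holomorphic in $\pi$ on a complex neighbourhood of $\pi^*$ independent of $k$, and that $|\mathcal N_k|\le C2^{-k}$ there.

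Note that $q$ and $r^\pm$ are polynomials in $\pi$, and so is $r^-\ell$ when $a=0$. Let $\nu:=k+js$, and assume first $(k,j)\ne(0,0)$. At the radii $r^+,\ r^+/2,\ 2r^-,\ r^-$ we have the values
\[
\frac{R_k^+}{(r^+)^{\nu}}:\quad1,\ \ 2^{-\nu},\ \ (2q)^\nu,\ \ q^\nu;\qquad\qquad
(r^-)^{\nu+a}R_k^-:\quad q^{\nu+a},\ \ (2q)^{\nu+a},\ \ 2^{-\nu-a},\ \ 1,
\]
each multiplied by a holomorphic function of $\pi$ that stays within $1/2$ of $1$, uniformly in $k$. For the logarithmic terms we used $\nu\ge1$, $|b_k|\le B^\nu$ and $(r^-)^{2\nu}\ell=(r^-)^{2\nu-1}(r^-\ell)$.

Both $q^\nu$ and $q^{\nu+a}$ are monomials in $q^s,q^{1-s}$ of degree at least $\max\{1,2k\}$. When these two variables have modulus at most $1/10$, the matrix of the values at $r^+,r^-$ is uniformly invertible, and the other four values are $O(2^{-k})$. This proves the claim for these modes.

If $k=j=0$, we use the basis formed by $R_0^+$ and by $(r^-)^aR_0^-$, $(r^+)^aR_0^-$ or $R_0^-/\ell$, according as $a>0$, $a<0$ or $a=0$. All the values are holomorphic in $\pi$. The matrix of the values at $r^+,r^-$ is triangular and invertible when $q^{|a|}=0$, respectively $1/\ell=0$. The claim follows.

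Let $X$ be the sum, over all necks, of two copies of the space of square summable sequences. Let $X_1$ be the analogous space with weight $1+k^2$. The matrices $\mathcal N_k$ define compact operators $\mathcal N(\pi):X\to X_1$, analytic in $\pi$.

\textbf{Step 2: The pieces.}
We pull each piece back to a fixed domain. Let $\chi$ be a smooth function, equal to $1$ on $[0,4\rho]$ and to $0$ on $[8\rho,\infty)$. For $I$ inner we set $z_{\xi_I}=\delta_I\Psi(z)$, where
\[
\Psi(z):=z+\sum_{J\text{ child of }I}\chi(|z-t_J^*|)\left(\frac{z-t_J^*+t_J}{1-\delta_I^2t_J(z-t_J^*)}-z\right).
\]
For $I=o$ we use the same formula in each cap, in the coordinate $z=z_{\xi_J^*}$, and the identity elsewhere. This leaves $T$ unchanged.

The map $\Psi$ is analytic in $\pi$ with values in $C^2$, commutes with conjugation, and is the identity at $\pi^*$. By \eqref{e:stereo}, $z_{\xi_J}=\delta_I(z-t_J^*)$ for $|z-t_J^*|\le4\rho$. Hence, in the variable $z$, the following objects do not depend on the parameters: the piece, its intersection with $Z$, the circles $\partial A_J$ and $\partial\Omega_I$ together with their angular variables, and the circles $\{|z_{\xi_i}|=\rho\delta_I\}$ around the leaves.

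By \eqref{e:stereo}, the form $\delta_I^{-a}F$ becomes a form with weight $|y|^a$ whose coefficients are analytic in $\pi$ with values in $L^\infty$. Here we use that $\operatorname{Im}\Psi/y$ is analytic in $\pi$ and uniformly close to $1$. At $\pi^*$ we obtain $2^a\int|\nabla w|^2|y|^a$ for $I$ inner. On the root piece, after adding $|Tw|^2$, we obtain $Q$. Both forms are coercive on the functions that vanish on the boundary circles.

An element of $X_1$ prescribes data on all the circles $\partial\Omega_I$. Since $\|Y_k\|_{H^1}\le C(1+k)$, a radial cut-off extends these data to $H^1$ functions vanishing on $Z$. So there are unique functions $w_I$ on $\Omega_I$ that take these data, vanish on $Z$, and satisfy \eqref{e:lin} for the test functions in $H^1_Z$ that vanish outside $\Omega_I$. The solution operators are analytic in $\pi$. Taking the traces of the $w_I$ on the circles $\partial A_J$, we get bounded linear operators $\mathcal S(\pi):X_1\times V\to X$, analytic in $\pi$.

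\textbf{Step 3: Gluing.}
Consider the equation
\begin{equation}\label{e:schwarz}
g=\mathcal S(\pi)\big(\mathcal N(\pi)g,p\big),\qquad g\in X.
\end{equation}
At true values it is solved by the traces of $c_{p,Z}$.

Conversely, let $g$ be a solution, with associated functions $w_I$. In each neck we solve the Dirichlet problem with data $g$ and with zero values on $Z$. By \eqref{e:schwarz}, the solution agrees with $w_I$ and $w_J$ on both boundary circles of the respective overlaps. It therefore agrees with them in the overlaps, because $F$ is coercive in $\BB$. The functions thus glue to an element of $H^1_Z$, which satisfies \eqref{e:lin} by a partition of unity. Hence \eqref{e:schwarz} has exactly one solution.

Equation \eqref{e:schwarz} has the form $(\mathrm{Id}-\mathcal T(\pi))g=\mathcal S(\pi)(0,p)$, with $\mathcal T$ compact and analytic. Near $\pi^*$ we write $\mathcal T=\mathcal T_0+\mathcal T_1(\pi)$, where $\mathcal T_0$ is a fixed operator of finite rank and $\|\mathcal T_1\|<1$. Let $\Delta(\pi)$ be the determinant of $\mathrm{Id}-\mathcal T_0(\mathrm{Id}-\mathcal T_1)^{-1}$ on the range of $\mathcal T_0$. Then $\mathrm{Id}-\mathcal T$ is invertible exactly when $\Delta\ne0$, and in particular at true values. By Cramer's rule $\Delta\,(\mathrm{Id}-\mathcal T)^{-1}$ extends analytically to a neighbourhood of $\pi^*$.

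We define $\mathcal M(\pi)p/\Delta(\pi)$ as the list formed by $Tw_o$ and by the means $m_i$ of $w_I$ on the circles $\{|z_{\xi_i}|=\rho\delta_I\}$, with weight $|\sin\theta|^a$. Here $I$ is the parent of the leaf $i$.

If $\xi_i\notin Z$, the cap bounded by this circle does not meet $Z$, and $c_{p,Z}$ is continuous there \cite{FKS}. Its mean on the circle of radius $r$ is a combination of $R_0^+$ and $R_0^-$, with $j=0$. Testing the equation with radial cut-offs shows that its flux $r^{1+a}\partial_r$ tends to $0$ at the center, which excludes $R_0^-$. Thus $m_i=R_0^+(\rho\delta_I)\,c_{p,Z}(\xi_i)$, and $R_0^+>0$.
\end{proof}

\begin{prop}\label{p:def}
The function $f$ is definable. So is the relation $c_{p,Z}=c_p$ between $p$ and a slit $Z$ of order $P$.
\end{prop}
\begin{proof}
We choose the charts so small that $\pi$ stays in a compact box on which $\Delta$ and $\mathcal M$ are analytic. By Lemma~\ref{l:cover}, Proposition~\ref{p:mero} and \eqref{e:lin}, $f_Z(p)$ is a definable function of $p$ and of the slit. Adding $x\in E\setminus Z$ to the marked points if necessary, we see that the condition $c_{p,Z}(x)\ge0$ is definable too. Hence so is the condition $c_{p,Z}\in\KK$. By Proposition~\ref{p:arcs},
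\[
f(p)=\min\{f_Z(p)\,:\,Z\text{ of order }P,\ c_{p,Z}\in\KK\}.
\]
Finally, $c_{p,Z}=c_p$ if and only if $Z$ attains this minimum.
\end{proof}

\subsection{Monotonicity in the logarithms}
In a chart we regard $p,t,q,\ell$ as independent variables. Where $\Delta(\pi)\neq0$ we define
\[
G(p,t,q,\ell):=|p|^2-p\cdot Tw_o,
\]
with $w_o$ obtained from \eqref{e:schwarz}. This is a quotient of analytic functions of $(p,\pi)$, and $G=f_Z(p)$ at true values. If $a\ne0$ there are no variables $\ell_J$, and the sums over $J$ below are absent.

\begin{prop}\label{p:mono}
Let the chart be sufficiently small. At true values such that $|p|\le1$ and $c_{p,Z}=c_p$,
\begin{equation}\label{e:dG}
dG=\nabla f(p)\cdot dp-\sum_J\Theta_J\Big(d\ell_J+\frac{dq_J}{q_J}\Big),\qquad0\le\Theta_J\le Cq_J^2.
\end{equation}
\end{prop}
\begin{proof}
\textbf{Step 1: Variations through true values.}
We have $f_Z(p')\le\GG_{p'}(c_p)$, with equality at $p'=p$. Hence $\nabla_pG=2(p-Tc_p)=\nabla f(p)$.

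A smooth variation $Z_h$ of the slit is induced by even diffeomorphisms $\Psi_h$ of the sphere that preserve $x_3$ and equal the identity outside $\BB$, with $\Psi_0=\mathrm{id}$. The smooth function $h\mapsto\GG_p(c_p\circ\Psi_h^{-1})$ is at least $f(p)$ and at least $f_{Z_h}(p)$, with equality in both cases at $h=0$. So the derivative of $f_{Z_h}(p)$ vanishes at $h=0$. This gives $\partial_tG=0$ and $q_J\partial_{q_J}G=\partial_{\ell_J}G$, with right-hand side $0$ if $a\ne0$. Thus the identity in \eqref{e:dG} holds with $\Theta_J:=-\partial_{\ell_J}G$.

It remains to estimate $\Theta_J$ when $a=0$. If $j=1$ in the neck $A_J$, then $G$ does not depend on $\ell_J$. So we assume $j\in\{0,2\}$. We index the modes by $m=\nu_k$, an integer with $m\ge m_0:=j/2$. In the neck we write
\[
c_p=\sum_m(c_m^+R_m^++c_m^-R_m^-)Y_m.
\]
The Wronskian $\mathsf w_m:=r\,(R_m^-\partial_rR_m^+-R_m^+\partial_rR_m^-)$ is constant. It equals $2m$ for $m\ge1$, and $1$ for $m=0$.

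\textbf{Step 2: A formula for $\Theta_J$.}
Increasing $\ell_J$ by $h$ replaces $R_m^-$ with $R_m^--hb_mR_m^+$ at the two inner radii, and changes nothing else in \eqref{e:schwarz}. Let $\dot w_{I'}$ be the derivatives at $h=0$ of the solutions on the pieces. They solve the equations with $p=0$, and they satisfy the gluing conditions in every neck other than $A_J$. In $A_J$ the gluing conditions are satisfied by $\dot w_I$ and $\dot w_J+\psi$, where
\[
\psi:=\sum_mb_mc_m^-R_m^+Y_m.
\]
By \eqref{e:moments} below this series converges, to a solution in $A_J$ that vanishes on $Z$. So $\dot w_I$ and $\dot w_J+\psi$ extend from the overlaps to a single solution $\tilde w$ in $A_J$.

Let $\chi$ be a radial cut-off, equal to $1$ for $r\le2r^-$ and to $0$ for $r\ge r^+/2$. The functions $\dot w_{I'}$, their extensions to the other necks, and $\tilde w-\chi\psi$ glue to some $w\in H^1_Z$. Since $F(\psi,\chi\zeta)=0$ for $\zeta\in H^1_Z$ supported in $A_J$, a partition of unity gives
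\[
Q(w,\zeta)=\int_{A_J}\nabla\chi\cdot(\zeta\nabla\psi-\psi\nabla\zeta)\,dx\,dy\qquad\text{for all }\zeta\in H^1_Z.
\]
We take $\zeta=c_p$ and use \eqref{e:lin}. This yields
\begin{equation}\label{e:Theta}
\Theta_J=p\cdot Tw=Q(w,c_p)=-\sum_{m\ge m_0}b_m\mathsf w_m(c_m^-)^2.
\end{equation}

\textbf{Step 3: The lowest mode dominates.}
We apply Green's formula to $c_p$ and $R_m^+Y_m$ in a cap bounded by a circle of the neck. The boundary term equals $\mathsf w_mc_m^-$.

If $j=0$, then $R_m^+Y_m$ is a normalized multiple of $h_m^+(r^2)\operatorname{Re}z^m$, which is smooth. Inside the cap, $\sigma_p$ is supported in $[-r^-,r^-]$. If $j=2$, then $R_m^+Y_m$ is a normalized multiple of $h_m^+(r^2)\operatorname{Im}(x+i|y|)^m$, which vanishes on $E$. Inside the cap, the trace of $c_p$ on $E$ is supported in $[-r^-,r^-]$. Up to positive factors bounded above and below independently of $m$, we obtain
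\[
\mathsf w_mc_m^-=\int_{-r^-}^{r^-}x^mh_m^+(x^2)\,\sigma_p\,\frac{dx}{1+x^2}\quad(j=0),\qquad
\mathsf w_mc_m^-=\int_{-r^-}^{r^-}m\,x^{m-1}h_m^+(x^2)\,c_p\,dx\quad(j=2).
\]
The functions $\sigma_p$ and $c_p$ are \emph{nonnegative} and bounded on $E$, by Lemma~\ref{l:f}(iii), and $\frac12\le h_m^+\le\frac32$. Therefore
\begin{equation}\label{e:moments}
0\le c_{m_0}^-\le Cr^-,\qquad|c_m^-|\le C(r^-)^{m-m_0}c_{m_0}^-.
\end{equation}
By Lemma~\ref{l:ode}, $-b_0\mathsf w_0=1$, $-b_1\mathsf w_1=4\Lambda$ and $|b_m|\le B^m$. So \eqref{e:Theta} and \eqref{e:moments} give
\[
\Theta_J=\big((4\Lambda)^{m_0}+O((r^-)^2)\big)(c_{m_0}^-)^2.
\]
Since $r^-\le q_J<\epsilon$, this proves the bounds in \eqref{e:dG}.
\end{proof}

\section{The epiperimetric inequality and its consequences}\label{s:epi}

\subsection{A \L ojasiewicz inequality}

\begin{teo}\label{t:loj}
Let $n=3$ and let $f$ be as in Section~\ref{s:red}.
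\begin{itemize}
\item[(i)] If $p_i$ is a bounded sequence with $0\ne f(p_i)\to0$, then $|\nabla f(p_i)|/|f(p_i)|\to\infty$.
\item[(ii)] There is $\gamma\in(0,1)$ such that, for every $R>0$ and some $\kappa_R>0$,
\[
|\nabla f(p)|^2\ge\kappa_R\,f(p)_+^{1+\gamma}\qquad\text{for }|p|\le R.
\]
\end{itemize}
\end{teo}
\begin{proof}
By homogeneity we may work in $\{|p|\le1\}$. Fix a sign, and suppose that $\pm f$ takes a positive value. Then the compact set $\{|p|\le1,\ \pm f=\eps\}$ is nonempty for small $\eps>0$. Let $\psi(\eps)$ be the minimum of $|\nabla f|$ on it. By Proposition~\ref{p:def} and Theorem~\ref{t:omin} we can select a definable minimum point $p(\eps)$.

\textbf{Step 1: Proof of (i).}
This is the argument of \cite{Kur}. Differentiating $\pm f(p(\eps))=\eps$ gives $1\le\psi|p'|$. The coordinates of $p$ are bounded and monotone near $0$, so $1/\psi$ is integrable near $0$. The definable function $\psi(\eps)/\eps$ has a limit in $[0,\infty]$, and this limit must therefore be $\infty$.

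\textbf{Step 2: A derivation.}
We regard definable germs as series, by Theorem~\ref{t:trans}. For a monomial $\nn$, let $v(\nn)\in\R$ be the coefficient of $\log(1/\eps)$ in the series $\log(1/\nn)$. Then $v$ is a homomorphism, $v(\nn^b)=b\,v(\nn)$ for $b\in\R$, and $v(\eps)=1$. We define
\[
\DD\Big(\sum x_\nn\nn\Big):=\sum v(\nn)\,x_\nn\nn.
\]
This is a derivation that commutes with infinite sums. Hence it obeys the chain rule for analytic functions of bounded arguments. Writing a positive series as $x_\nn\nn(1+h)$ with $h$ infinitesimal, we see that it also obeys the chain rule for real powers. Moreover $\DD\eps=\eps$, and for each $x$ there is a real $C$ with $|\DD x|\le C|x|$.

We call $\nn$ \emph{moderate} if $|\log\nn|\le C\log(1/\eps)$ for some real $C$. In this case $\log\nn/\log\eps$ differs from $v(\nn)$ by an infinitesimal. A monomial $\nn\le1$ that is not moderate is smaller than every power of $\eps$. We need two facts.

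(a) \emph{If $x$ is bounded, then $|\DD x|\le\eps^b$ for some real $b>0$.} Indeed, if $\DD x\neq0$, its leading monomial $\nn$ satisfies $\nn\le1$ and $v(\nn)\ne0$. If $\nn$ is moderate, then $v(\nn)>0$ and $\nn\le\eps^{v(\nn)/2}$. Otherwise $\nn\le\eps$.

(b) \emph{Let $0<q\le1/2$ and $\ell=\log(1/q)$. Then either $\DD\ell+\DD q/q\ge0$, or $q^2|\DD\ell+\DD q/q|\le\eps^3$.} To see this write $q=q_\nn\nn(1+h)$, with $\nn\le1$ and $h$ infinitesimal. The contributions of $1+h$ cancel, and
\[
\DD\ell+\DD q/q=v(\nn)-\DD\log\nn.
\]
Suppose that $\nn$ is moderate. Every monomial $\mathfrak u$ of $\log\nn$ satisfies $1<\mathfrak u\le\log(1/\eps)$, and so $v(\mathfrak u)=0$. The right-hand side then equals $v(\nn)\ge0$. If $\nn$ is not moderate, the right-hand side is $O(\ell)$, and $q^2\ell\le q$ is smaller than every power of $\eps$.

\textbf{Step 3: Proof of (ii).}
We take the sign $+$. By Propositions~\ref{p:arcs} and~\ref{p:def} we can select definably a slit $Z(\eps)$ with $c_{p(\eps),Z(\eps)}=c_{p(\eps)}$, together with parameters $(t(\eps),q(\eps))$ in one of finitely many small charts. For small $\eps$ the chart and the type are constant. With $\ell_J=\log(1/q_J)$ we have
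\[
\eps=G\big(p(\eps),t(\eps),q(\eps),\ell(\eps)\big).
\]
The right-hand side is a quotient of analytic functions of the bounded germs $p$ and $\pi$, with nonzero denominator. By \eqref{e:pi}, $\pi$ is built from $t,q,\ell$ with products and real powers. So we may apply $\DD$ and use the chain rule.

The relations \eqref{e:dG} among the partial derivatives of $G$ hold for all small real $\eps$, hence also for the corresponding series. Using (a) and (b), we get
\[
\eps=\DD\eps=\nabla f(p)\cdot\DD p-\sum_J\Theta_J\Big(\DD\ell_J+\frac{\DD q_J}{q_J}\Big)\le\psi\,\eps^b+\eps^2
\]
for some $b\in(0,\frac12)$. Thus $\psi(\eps)\ge\frac12\eps^{1-b}$ for all small real $\eps$. This proves (ii), with $\gamma:=1-2b$, where $f$ is small. Where $f$ is bounded away from $0$, Euler's identity gives $|\nabla f|\ge2f$, which is enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3d}(i)]
Suppose that $\la_i\in\mathcal A\setminus\{\la\}$ converge to $\la$. Let $c_i$ be traces of $\la_i$-homogeneous solutions with $\|c_i\|=1$, and set $\eps_i:=\la_i(\la_i+1+a)-\Lambda\neq0$. The variational inequality for $c_i$ gives
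\[
F(c_i)=\eps_i,\qquad F(c_i,w-c_i)\ge-|\eps_i|\,\|w-c_i\|\quad\text{for }w\in\KK.
\]
With $p_i:=Tc_i$ and $w:=c_{p_i}$ we obtain
\[
0\le F(c_i)-f(p_i)=-2F(c_i,w-c_i)-Q(w-c_i)\le\eps_i^2.
\]
So $f(p_i)/\eps_i\to1$, while $|\nabla f(p_i)|\le C|\eps_i|$ by Lemma~\ref{l:f}(ii). This contradicts Theorem~\ref{t:loj}(i).
\end{proof}

\subsection{Epiperimetric inequality}
\begin{proof}[Proof of Theorem~\ref{t:epi}]
We use the exponent $\gamma$ of Theorem~\ref{t:loj}. We write points of $\R^n$ as $(x,y)\in L^\perp\times L$, where $L^\perp\simeq\R^3$ contains the $x_n$-axis.

\textbf{Step 1: Projection on functions of three variables.}
Let $n\ge4$. The points of $\Sp^{n-1}$ have the form $(\varrho\theta,y)$, with $\theta\in\Sp^2$, $|y|\le1$ and $\varrho=\sqrt{1-|y|^2}$. In these variables $d\omega_n=\varrho^{1+a}\,d\omega_3\,dy$. For $w$ on $\Sp^2$ and $\zeta$ on $\Sp^{n-1}$ we set
\[
w^\sharp(\varrho\theta,y):=\varrho^\la w(\theta),\qquad
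\bar\zeta(\theta):=\frac1{\mathsf b}\int_{|y|<1}\zeta(\varrho\theta,y)\,\varrho^{\la-1+a}\,dy,\qquad
\mathsf b:=\int_{|y|<1}\varrho^{2\la-1+a}\,dy.
\]
Both maps preserve the sign on $\{x_n=0\}$, and the average of $w^\sharp$ is $w$. Both are bounded in $L^2$ and in $H^1$. For the average this follows from the Cauchy--Schwarz inequality, because $\varrho^{2\la-3+a}$ is integrable when $\la>s$.

The homogeneous extension of $w^\sharp$ does not depend on $y$. We apply \eqref{e:slice2} to it with $\psi=\chi(r)\zeta$, once in $\R^n$ and once in each slice $\{y=\mathrm{const}\}$. Comparing the results gives
\[
F_n(w^\sharp,\zeta)=\mathsf b\,F_3(w,\bar\zeta).
\]
Let $c^\perp:=c-\bar c^{\,\sharp}$. Its average is zero, and so
\begin{equation}\label{e:split}
F_n(w^\sharp+\vartheta c^\perp)=\mathsf bF_3(w)+\vartheta^2F_n(c^\perp)\qquad\text{for }\vartheta\in\R.
\end{equation}
For $n=3$ we simply set $\bar c=c$, $w^\sharp=w$, $\mathsf b=1$ and $c^\perp=0$.

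\textbf{Step 2: A Poincar\'e inequality.}
We claim that
\begin{equation}\label{e:poinc}
\|c^\perp\|^2\le C\,Y^2,\qquad Y^2:=\int_{B_1}|\nabla_Lc|^2\,d\mu_a.
\end{equation}
The projection $c\mapsto\bar c^{\,\sharp}$ is bounded in $L^2$. So it suffices to find some $\la$-homogeneous function of $x$ alone within distance $CY$ of $c$.

Let $M_R(x)$ be the mean of $c(x,\cdot)$ on $\{|y|<R\}$. The function $\tilde c(x):=M_{|x|}(x)$ is $\la$-homogeneous. By the Poincar\'e inequality in $y$ and by homogeneity, the norm of $c-M_1$ in $L^2(\{|x|<1,|y|<1\},\mu_a)$ is at most $CY$. Moreover $|\partial_RM_R(x)|$ is bounded by the mean of $|\nabla_Lc(x,\cdot)|$ on $\{|y|<R\}$. By scaling,
\[
\|M_1-\tilde c\|_{L^2(\{|x|<1\},\mu_a)}\le\int_0^1\|\partial_RM_R\|_{L^2(\{|x|<R\},\mu_a)}\,dR\le CY\int_0^1R^{\la-1+\frac{3+a}2}\,dR.
\]
This proves \eqref{e:poinc}.

\textbf{Step 3: A direction of descent.}
We apply Lemma~\ref{l:f}(ii) to $\bar c$, whose $L^2$ norm is bounded. Let $p:=T\bar c$, $w:=c_p$ and $d:=F_3(\bar c)-f(p)$. Suppose that $F_3(\bar c)>0$. Then either $d\ge F_3(\bar c)/2$, or $f(p)\ge F_3(\bar c)/2$. In the second case Theorem~\ref{t:loj}(ii) gives $Cd\ge|\nabla f(p)|^2\ge\kappa F_3(\bar c)^{1+\gamma}$. In all cases $\Phi(F_3(\bar c))\le Cd$.

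Let $d':=\mathsf bd+F_n(c^\perp)_+$. By \eqref{e:split} and Lemma~\ref{l:f}(ii),
\begin{equation}\label{e:dprime}
\Phi\big(W_\la(c)\big)\le Cd',\qquad\|w^\sharp-c\|^2\le Cd'+2\|c^\perp\|^2.
\end{equation}
For $\eta\in[0,1]$ the function $c_\eta:=c+\eta(w^\sharp-c)=(\bar c+\eta(w-\bar c))^\sharp+(1-\eta)c^\perp$ belongs to $\KK$. Since $F_n(c^\perp)\ge-\Lambda\|c^\perp\|^2$, the same two results give
\[
F_n(c_\eta)\le F_n(c)-\eta\,\mathsf bd-\eta(2-\eta)F_n(c^\perp)\le F_n(c)-\eta d'+2\Lambda\|c^\perp\|^2.
\]

\textbf{Step 4: The competitor.}
For $\vartheta\in(0,1)$ let $v:=r^\la c_{\vartheta(1-r)}$, which belongs to $\mathfrak A_c$. By \eqref{e:slice} and Step~3,
\[
W_\la(v)\le W_\la(c)-\frac{\vartheta d'}{\beta(\beta+1)}+C\vartheta^2d'+C\|c^\perp\|^2.
\]
We fix $\vartheta$ small and conclude by \eqref{e:poinc} and \eqref{e:dprime}.
\end{proof}

\begin{oss}\label{r:sharp}
For $n=3$, $\la=2$ and $s\le1/2$ the inequality fails with $\gamma=0$. Let
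\[
\phi_\eps:=x_1^2-\eps x_2^2-\frac{1-\eps}{1+a}\,x_3^2,
\]
which lies in the kernel of $F$ but not in $\KK$. Set $p:=T\phi_\eps$ and $w:=c_p-\phi_\eps\neq0$. Then $Q(w,\zeta)=\int_E\sigma_p\zeta$. As $\eps\downarrow0$ we have $c_p\to\phi_0$ uniformly on $E$, so the support of $\sigma_p$ shrinks to the two points $\pm e_2$. Points have zero capacity when $s\le1/2$. Hence $w/\sqrt{Q(w)}\rightharpoonup0$, and $|Tw|^2=o(Q(w))$.

Now $F(c_p)=Q(w)-|Tw|^2$, and $F(c_p,\zeta)\ge-Tw\cdot T\zeta$ whenever $c_p+\zeta\in\KK$. By \eqref{e:slice2} and the Poincar\'e inequality, every $v\in\mathfrak A_{c_p}$ satisfies
\[
W_2(v)\ge W_2(c_p)-C|Tw|^2=(1-o(1))\,W_2(c_p).
\]
\end{oss}

\subsection{Decay of the frequency}
For $x\in\Gamma_\la(u)$ we write $e_x(r):=N^x(r)-\la\ge0$. In the notation of Lemma~\ref{l:freq}, on $\partial B_1$ we have $|\nabla c-\nabla\tilde u|=|\partial_\nu\tilde u-\la\tilde u|$. So Theorem~\ref{t:epi} and Lemma~\ref{l:freq} give, for a.e.\ $r$ with $e_x(r)\le1$,
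\begin{equation}\label{e:ode}
e_x^{1+\gamma}\le C\Big(re_x'+e_x^2+\frac{r^2}{H^x(r)}\int_{\partial B_r(x)}|\nabla_Lu|^2|x_n|^a\,d\HH^{n-1}\Big).
\end{equation}

\begin{prop}[Decay in dimension three]\label{p:decay3}
Let $n=3$. There are $e_0,C>0$, depending on $s$ and $\la$, such that if $x\in\Gamma_\la(u)$ and $e_x(r_0)\le e_0$, then $e_x(r)\le C(\log(r_0/r))^{-1/\gamma}$ for $r<r_0$.
\end{prop}
\begin{proof}
The last term of \eqref{e:ode} vanishes, and $e_x^2$ can be absorbed because $\gamma<1$. We then integrate the inequality $e_x^{1+\gamma}\le Cre_x'$.
\end{proof}

In higher dimension we control the last term of \eqref{e:ode} by using other points of $\Gamma_\la(u)$.

\begin{lem}\label{l:span}
Let $n\ge4$ and $\sigma\in(0,1)$. There are $e_1\in(0,1)$ and $C_1$, depending on $n,s,\la,\sigma$, with the following property. Let $x^0,\dots,x^{n-3}\in\Gamma_\la(u)$ have mutual distances at most $r$, with $B_{4r}(x^i)\Subset B_1$ and $e_{x^i}(4r)\le e_1$. Suppose that each $x^i$, $i\geq1$, has distance at least $\sigma r$ from the affine span of the previous points. Then
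\[
\max_ie_{x^i}(r)^{1+\gamma}\le C_1\sum_i\big(e_{x^i}(4r)-e_{x^i}(r)\big).
\]
\end{lem}
\begin{proof}
We rescale so that $r=1$. Let $\mathcal D$ be the sum on the right. Let $x$ be one of the points for which $e:=e_x(1)$ is maximal, and normalize $u$ so that $H^x(2)=1$. By \eqref{e:HD} each $H^{x^i}$ is increasing and doubling on $(0,4]$. Since
\[
H^{x^i}(1)\le\int_{B_2(x^i)}u^2\,d\mu_a\le\int_{B_3(x)}u^2\,d\mu_a\le C,
\]
we have $H^{x^i}\le C$ on $[1,4]$. On this interval also $e_{x^i}\le e+\mathcal D$.

The annulus $A:=B_3(x)\setminus B_2(x)$ is contained in $B_4(x^i)\setminus B_1(x^i)$ for each $i$. Integrating the formula for $X$ in Lemma~\ref{l:freq}, we get
\[
\int_A\big((y-x^i)\cdot\nabla u(y)-\la u(y)\big)^2\,d\mu_a(y)\le C(\mathcal D+e^2).
\]
The difference of the expressions in parentheses for $0$ and for $i$ is $(x^i-x^0)\cdot\nabla u$. With $L:=\operatorname{span}\{x^i-x^0\}$ it follows that $\int_A|\nabla_Lu|^2\,d\mu_a\le C_\sigma(\mathcal D+e^2)$.

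We now integrate \eqref{e:ode} at $x$ over the radii in $(2,3)$, and obtain $e^{1+\gamma}\le C_\sigma(\mathcal D+e^2)$. The last term can be absorbed if $e_1$ is small.
\end{proof}

\begin{prop}[Decay in higher dimension]\label{p:decayn}
Let $n\ge4$. Then $e_x(r)=O(|\log r|^{-1/\gamma})$ as $r\downarrow0$, for all $x\in\Gamma_\la(u)$ outside a set of Hausdorff dimension at most $n-4$.
\end{prop}
\begin{proof}
Fix $\eps\in(0,1)$ and an integer $M\ge n/\eps$. We choose $\sigma\le1/4$ so small that $\sigma^{-\eps}\ge2$ and that the following holds. Every subset of $\R^{n-1}$ of diameter at most $r$ is a union of at most $\sigma^{-n}$ sets of diameter at most $\sigma r$. If the subset lies within distance $\sigma r$ of an affine plane of dimension $n-4$, then $\sigma^{-(n-4+\eps)}$ sets suffice.

Let $a_j(x):=e_x(\sigma^j)$. The set $\Gamma_\la(u)$ is the union over $j_0$ of the sets
\[
S:=\{x\in\Gamma_\la(u):B_{\sigma^{j_0}}(x)\Subset B_1,\ a_{j_0}(x)\le e_1\}.
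\]
We fix one of them. For integers $m>j_0$ and $0\le l\le m$ we define
\[
\tau_l:=\frac{2^{-l(1+\gamma)}}{nC_1},\qquad S_{m,l}:=\{x\in S:a_{Mm}(x)\ge2^{-l},\ a_m(x)\le m\tau_l\}.
\]

\textbf{Step 1: Covering $S_{m,l}$.}
We call $j\in(m,Mm]$ \emph{bad} for $x\in S_{m,l}$ if $a_{j-1}(x)-a_j(x)>\tau_l$. Each point has at most $m$ bad indices. We split $S_{m,l}$ into at most $2^{Mm}\le\sigma^{-\eps Mm}$ classes, according to the set of bad indices.

Let $j$ not be bad for a given class. A subset of the class with diameter at most $\sigma^j$ cannot contain points as in Lemma~\ref{l:span} with $r=\sigma^j$. Otherwise we would get $2^{-l(1+\gamma)}\le C_1(n-2)\tau_l$, which is false. So this subset lies within distance $\sigma^{j+1}$ of an affine plane of dimension $n-4$.

We start from a covering of the class by $C\sigma^{-nm}$ sets of diameter at most $\sigma^{m+1}$, and we subdivide for $j=m+1,\dots,Mm$. Summing over the classes, we find that $S_{m,l}$ is covered by at most
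\[
C\,\sigma^{-\eps Mm}\,\sigma^{-2nm}\,\sigma^{-(n-4+\eps)Mm}\le C\sigma^{-(n-4+4\eps)Mm}
\]
sets of diameter at most $\sigma^{Mm}$. Consequently, the points that belong to $\bigcup_{l\le m}S_{m,l}$ for infinitely many $m$ form an $\HH^{n-4+5\eps}$-null set.

\textbf{Step 2: Decay at the other points.}
Let $x\in S$ be any other point, and let $m$ be large. If $a_{Mm}\ge2^{-m}$, we choose $l\le m$ with $2^{-l}\le a_{Mm}<2^{1-l}$. Since $x\notin S_{m,l}$, we have $a_m>m\tau_l$. Thus
\[
a_{Mm}<2^{-m}\qquad\text{or}\qquad m\,a_{Mm}^{1+\gamma}\le Ca_m.
\]
For $y_k:=M^{k/\gamma}a_{M^k}$ and $k$ large, this gives $y_{k+1}\le\max\{1,(Cy_k)^{1/(1+\gamma)}\}$. So $(y_k)$ is bounded, and by monotonicity $a_j=O(j^{-1/\gamma})$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Nondegeneracy and uniqueness of blow-ups}

\begin{prop}\label{p:uniq}
Let $n\geq3$ and $x\in\Gamma_\la(u)$, and suppose that $e_x(r)=O(|\log r|^{-1/\gamma})$. Then \eqref{e:rate} holds at $x$, with a nonzero $\la$-homogeneous solution $u_x$.
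\end{prop}
\begin{proof}
Let $t:=\log(1/r)$, and regard $e=e_x$ as a function of $t$. On $\partial B_1$ we write $u_{x,r}=h(t)c(t)$, with $h>0$ and $\|c\|=1$. By \eqref{e:HD} and Lemma~\ref{l:freq}, $\dot h=-eh$ and $\|\dot c\|^2=-\dot e/2$. Hence
\[
\int_{t}^{2t}\big(\|\dot c\|+|\dot h|/h\big)\le\sqrt{t\,e(t)}+t\,e(t)\le Ct^{-\alpha}.
\]
Summing over dyadic intervals, we see that $c$ and $\log h$ converge, with rate $t^{-\alpha}$. The limit of $hc$ is a positive multiple of the trace of a blow-up.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:3d}(ii) and of Theorem~\ref{t:nd}]
For $n=3$ we combine Propositions~\ref{p:decay3} and~\ref{p:uniq}.

For $n\ge4$ we use Almgren's stratification (see \cite{White}, and \cite{FS18} for this problem). It states that, outside a set of Hausdorff dimension at most $n-4$, every free-boundary point has a blow-up that is invariant along $n-3$ independent directions of $\{x_n=0\}$. The frequency of such a point belongs to $\mathcal A$, which is countable by Theorem~\ref{t:3d}(i). It remains to apply Propositions~\ref{p:decayn} and~\ref{p:uniq} for each $\la\in\mathcal A$.
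\end{proof}

\section{The regularity of the free-boundary}\label{s:reg}
\begin{proof}[Proof of Theorem~\ref{t:3d}(iii)]
Let $x_0\in\Gamma_\la(u)$. The frequency is upper semicontinuous and $\mathcal A$ is discrete. So the intersection $S$ of $\Gamma_\la(u)$ with a small closed ball around $x_0$ is compact. We may also assume that $e_x(r_0)\le e_0$ on $S$, for a fixed $r_0$.

The estimates in Propositions~\ref{p:decay3} and~\ref{p:uniq} are then uniform on $S$. Therefore $u_{x,r}\to u_x$ in $L^2_{\rm loc}(\R^3,\mu_a)$ uniformly for $x\in S$, and $x\mapsto u_x$ is continuous on $S$.

Let $x_i\ne y_i$ be points of $S$ that converge to $x$. Set $r_i:=|y_i-x_i|$, and suppose that $(y_i-x_i)/r_i\to\nu$. Both $u_{x_i,r_i}$ and $u_{y_i,r_i}$ converge to $u_x$, and so $u_x(\cdot+\nu)=u_x$. By homogeneity, $u_x$ is invariant along $\nu$.

There cannot be two independent such directions. Otherwise $u_x$ would be a nonzero multiple of $|x_3|^\la$, which forces $\la=2s<1+s$. Hence the secant lines of $S$ have a unique limit at each accumulation point.

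If $x_0$ is isolated in $S$ there is nothing to prove. Otherwise, near $x_0$ the set $S$ is a Lipschitz graph over a compact subset of the limit line at $x_0$, and its difference quotients extend continuously to the diagonal. By Whitney's extension theorem it lies in the graph of a $C^1$ function.
\end{proof}

\appendix
\section{Appendix}
We consider even weak solutions of the equation associated with \eqref{e:stereo} in an annulus $\{r^-<r<r^+\}$. We impose the Dirichlet condition on $j\in\{0,1,2\}$ of the two segments $\{\theta=0\}$ and $\{\theta=\pi\}$, and the natural condition on the others. We set $\nu_k:=k+js$ for $k\ge0$.

\begin{lem}\label{l:ode}
The angular problem $-(\sin^a\theta\,Y')'=\mu\sin^a\theta\,Y$ has a basis of eigenfunctions $Y_k$, with eigenvalues $\nu_k(\nu_k+a)$. We extend them evenly and normalize them in $L^2((-\pi,\pi),|\sin\theta|^a)$. The coefficient of a solution along $Y_k$ is a linear combination of
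\[
R_k^+=r^{\nu_k}h_k^+(r^2),\qquad R_k^-=r^{-\nu_k-a}h_k^-(r^2)+b_kR_k^+\log(r/r^+),
\]
where $h_k^\pm$ and $b_k$ do not depend on $r^\pm$ and have the following properties.
\begin{itemize}
\item[(i)] There is $B=B(s,\la)\geq1$ such that $|b_k|\le B^{\nu_k}$, and the $l$-th Taylor coefficient of $h_k^\pm$ is bounded by $B^l$.
\item[(ii)] We have $b_k=0$ unless $a=0$ and $j\ne1$. If $a=0$ and $\nu_k=1$, then $b_k=-2\Lambda$.
\item[(iii)] We have $h_k^\pm(0)=1$, except that $h_0^-(0)=0$ and $b_0=-1$ when $a=\nu_0=0$.
\end{itemize}
\end{lem}
\begin{proof}
In the variable $x=\cos\theta$ the angular equation is $(1-x^2)Y''-(1+a)xY'+\mu Y=0$. Its exponents at $x=\pm1$ are $0$ and $s$. So the eigenfunctions are Jacobi polynomials of degree $k$, multiplied by $(1\mp x)^s$ for each Dirichlet end. They are complete by the density of polynomials. Their growth $x^{\nu_k}$ at infinity gives $\mu=\nu_k(\nu_k+a)$.

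Write the coefficient along $Y_k$ as $(r/(1+r^2))^{-a/2}v(r)$, and let $m:=\nu_k+a/2$. From \eqref{e:stereo} we get
\[
(r\partial_r)^2v=\big(m^2-U(r^2)\big)v,\qquad U(x):=\Big(4\Lambda+a(a+2)\Big)\frac{x}{(1+x)^2}=\sum_{i\ge1}U_ix^i.
\]
The series $v=r^{\pm m}\sum_lh_l^\pm r^{2l}$, with $h_0^\pm=1$, is a solution if
\[
4l(l\pm m)\,h_l^\pm=-\sum_{i=1}^lU_ih_{l-i}^\pm.
\]
For $j=0,1,2$ we have $m=k+\frac a2$, $k+\frac12$ and $k+1-\frac a2$ respectively. Unless $a=0$ and $j\ne1$, the numbers $|4l(l\pm m)|$ with $l\ge1$ are therefore bounded below by a constant $\delta\in(0,1]$ independent of $k$. If $\sum_i|U_i|B^{-i}\le\delta$, induction gives $|h_l^\pm|\le B^l$. The remaining factor $(1+r^2)^{a/2}$ only changes $B$.

Now let $a=0$ and $j\ne1$, so that $m=\nu_k$ is an integer. The argument for $h^+$ is unchanged, with $\delta=1$. For the second solution we add the term $b_kR_k^+\log(r/r^+)$, and the recurrence becomes
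\[
4l(l-m)h_l^-+\sum_{i=1}^lU_ih_{l-i}^-+2b_k(2l-m)h_{l-m}^+=0,
\]
where the last term is absent for $l<m$. If $m\ge1$, then $|h_l^-|\le B^l$ for $l<m$. The equation with $l=m$ determines $b_k$ and gives $|b_k|\le B^m$. For $m=1$ it gives $b_k=-U_1/2=-2\Lambda$. If $m=0$ we take $b_k=-1$. In both cases we set $h_m^-:=0$.

For $l>m$ we have $2(2l-m)\le4l(l-m)$, and so
\[
|h_l^-|\le\frac14\sum_{i=1}^l|U_i|\,|h_{l-i}^-|+B^l.
\]
By induction $|h_l^-|\le(2B)^l$, and we replace $B$ with $2B$.
\end{proof}

\end{document}
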